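\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}

\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title[Good and bad polynomials for recurrence]{Multiple recurrence
along prescribed polynomials but not topological recurrence along any
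other}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Given any family $\mathcal{P}$ of integer polynomials vanishing at
  $0$, we construct a set $S$ such that $p(S)$ is a set of multiple
  recurrence for every $p\in\mathcal{P}$, while $q(S)$ is not even a
  set of topological recurrence unless $q$ is proportional to a member
  of $\mathcal{P}$. In particular, Szemer\'edi's theorem can hold with
  differences in a set whose squares generate a graph of finite
  chromatic number. On the way we show that no list of tests of
  polynomial complexity characterizes topological recurrence.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

Since Furstenberg's proof of Szemer\'edi's theorem \cite{Fu}, the
common differences of progressions in dense sets have been studied as
return times of dynamical systems. Bergelson and Leibman \cite{BL}
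showed that these differences can be taken among the values of any
integer polynomial that vanishes at $0$. Writing $[N]=\{1,\ldots,N\}$,
we record the case of their result that is needed later:

\begin{theorem}[{\bf Bergelson and Leibman}]\label{T:BL}
  Let $v\colon\Z\to\Z^s$ be a polynomial map with $v(0)=0$, and let
  $\ell\in\N$ and $\delta>0$. If $N$ is large enough, every subset of
  $[N]^s$ of density at least $\delta$ contains
  $x,x+v(j),\ldots,x+\ell v(j)$ for some $x$ and some $j\in\N$.
\end{theorem}

We are concerned with what happens when the variable is restricted to
a subset of $\N$.

\begin{definition}
  A set $D\subset\N$ is \emph{$(\delta,\ell)$-recurrent} if, whenever
  $(X,\mathcal{X},\mu,T)$ is a probability preserving system and
  $\mu(A)\geq\delta$, some $n\in D$ satisfies
  $$
  \mu(A\cap T^{-n}A\cap\cdots\cap T^{-\ell n}A)>0.
  $$
  It is a set of \emph{$\ell$-recurrence} if this holds for all
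  $\delta>0$, and of \emph{multiple recurrence} if it holds for all
  $\delta>0$ and all $\ell$.

  Let $\chi(D)$ be the chromatic number of the graph on $\Z$ that joins
  $x$ and $y$ when $|x-y|\in D$. We call $D$ a set of \emph{topological
  recurrence} if $\chi(D)=\infty$. Equivalently (see \cite{K,GKR}), every
  nonempty open set $U$ in a minimal system has
  $U\cap T^{-n}U\neq\varnothing$ for some $n\in D$. If this holds for
  all translations of tori, $D$ is a set of \emph{Bohr recurrence}.
\end{definition}

Thus multiple recurrence implies $1$-recurrence, which implies
topological recurrence, which implies Bohr recurrence. For
$p\in\Z[n]$ we put $p(S)=\{|p(n)|\colon n\in S\}\setminus\{0\}$, and we
write $S^k$ when $p(n)=n^k$.

Frantzikinakis, Lesigne and Wierdl \cite{FLW1} separated
$(k-1)$-recurrence from $k$-recurrence by observing that if $S$ is a
set of $k$-recurrence, then $S^k$ is a set of Bohr recurrence. They
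pointed to two problems about improving this conclusion. The first is
whether $S^k$ must be a set of $1$-recurrence; it was asked again in
\cite{FLW2}, also for the squares of a set of multiple recurrence (see
also \cite[Problem~5]{Fr}). The second is Katznelson's problem \cite{K}
of whether Bohr recurrence implies topological recurrence; see
\cite{GKR} for its history.

Griesmer \cite{Gri} constructed a set of $2$-recurrence whose squares
are not a set of $1$-recurrence. His obstruction is modeled on the
example of K\v{r}\'{\i}\v{z} \cite{Kr} and gives no bound on the
chromatic number. Alweiss \cite{Alw} disproved the analogue of
Katznelson's problem for three-term progressions, but his set, in the
form given by Green \cite{Gr}, is a set of topological recurrence. A
positive answer to either of the two problems would give a positive
answer to the first part of the following:

\begin{question}
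  If $S$ is a set of multiple recurrence, must $S^2$ be a set of
  topological recurrence? More generally, for which polynomials $p,q$
  does multiple recurrence of $p(S)$ force topological recurrence of
  $q(S)$?
\end{question}

There is one trivial case. A set $D$ is a set of $\ell$-recurrence if
and only if $aD$ is, where $a\in\N$ (use $T^a$ in one direction and a
tower of height $a$ in the other). So proportional polynomials behave
alike. Our main result is that there is no other relation.

\begin{bigthm}\label{T:A}
  Let $\mathcal{P}\subset\Z[n]$ be a nonempty family of nonconstant
  polynomials that vanish at $0$. There is a set $S\subset\N$ such that:

  \textup{(i)} $p(S)$ is a set of multiple recurrence for every
  $p\in\mathcal{P}$;

  \textup{(ii)} $q(S)$ is not a set of topological recurrence for any
  nonconstant $q\in\Z[n]$ that is not a rational multiple of a member
  of $\mathcal{P}$.
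\end{bigthm}

With $\mathcal{P}=\{n\}$ we get a set $S$ of multiple recurrence such
that no $S^k$ with $k\geq2$ is a set of topological recurrence. This
single set answers the Question, and hence both problems above, in the
negative.

It was shown in \cite{FLW2} that the exponents $k$ for which $S^k$ is
a set of $1$-recurrence can be prescribed freely. Theorem~\ref{T:A}
does this with the strongest of our properties at the good exponents,
and with the failure of topological recurrence at the bad ones. By the
observation of \cite{FLW1}, ``topological'' cannot be replaced by
``Bohr'' in (ii).

The colorings come from a general principle.

\begin{definition}
  A family $\mathcal{W}$ of subsets of $\N$ has \emph{polynomial
  complexity} if there is $C$ such that, for every $N\geq2$, there are
  at most $N^C$ distinct sets $W\cap[N]$ with $W\in\mathcal{W}$.
\end{definition}

For instance, for fixed $m$ the Bohr sets
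$\{n\colon\max_{j\leq m}\norm{n\alpha_j}<1/m\}$, $\alpha\in\T^m$, form
such a family. Here $\norm{\cdot}$ denotes the distance to $\Z$.

\begin{bigthm}\label{T:B}
  Let $\mathcal{W}$ be a countable union of families of polynomial
  complexity. If every set of topological recurrence intersects all
  members of $\mathcal{W}$, then so does some set $D$ with
  $\chi(D)\leq2\cdot3^{12}$.
\end{bigthm}

Here is the plan. Section~\ref{S:bad} is elementary. There we build
sets of bounded chromatic number that intersect all members of a given
family of polynomial size (Proposition~\ref{P:hit}), and we deduce
Theorem~\ref{T:B}. In Section~\ref{S:good} we consider the values taken
by certain forms on the common differences of the progressions in a
dense set. We prove that they always contain a member of a fixed family
of polynomial size, so that Proposition~\ref{P:hit} applies. This leads
to Theorem~\ref{T:A}. Section~\ref{S:comb} restates the result in terms
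of sets of integers.

Throughout, $\kappa=3^{12}$ and $e(t)=e^{2\pi it}$, and $\E$ denotes an
average or an expectation.

\section{Bad sets for topological recurrence}\label{S:bad}

We begin with two probabilistic lemmas. For $h\geq1$, $n\geq3$ and
$\theta\in\T^n$, let
$$
\mathcal{H}(\theta)=\big\{\rho\in\N\colon
\norm{\rho\theta_s-1/2}\leq1/n
\text{ for all but at most $h$ indices } s\in[n]\big\}.
$$
These are the Bohr--Hamming balls used in \cite{Kr} and \cite{Gri}. The
$h$ free coordinates make a random ball very unlikely to miss a given
set.

\begin{lemma}\label{L:ball}
  Let $W\subset\N$ be finite and nonempty, and let $\theta$ be uniform
  in $\T^n$. Then $W\cap\mathcal{H}(\theta)=\varnothing$ with
  probability $O_{h,n}(|W|^{-h})$.
\end{lemma}

\begin{proof}
  Let $I=[1/2-1/n,1/2+1/n]\subset\T$, and fix a real trigonometric
  polynomial $f\leq{\bf 1}_I$ with integral at least $1/n$. If
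  $V\subset\N$ is finite and nonempty and $t$ is uniform in $\T$, then
  $\sum_{\rho\in V}f(\rho t)$ has mean at least $|V|/n$ and standard
  deviation at most $|V|^{1/2}\sum_j|\hat f(j)|$. So with probability
  $1-O_n(1/|V|)$, at least $|V|/(2n)$ elements $\rho\in V$ have
  $\rho t\in I$.

  Put $V_0=W$ and reveal $\theta_1,\ldots,\theta_n$ in turn. Let
  $V_s=\{\rho\in V_{s-1}\colon\rho\theta_s\in I\}$ if this set has at
  least $|V_{s-1}|/(2n)$ elements. Otherwise let $V_s=V_{s-1}$, and say
  that $s$ is skipped. We always have $|V_s|\geq(2n)^{-n}|W|$, so given
  the past, each index is skipped with probability $O_n(1/|W|)$. Hence
  $h$ or more indices are skipped with probability
  $O_{h,n}(|W|^{-h})$. If fewer are skipped, the nonempty set $V_n$
  lies in $\mathcal{H}(\theta)$.
\end{proof}

The second lemma is a variant of a result of Alon \cite{Al} on cyclic
groups.

\begin{lemma}\label{L:random}
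  Let $Y$ be large, and let $\xi_1,\ldots,\xi_t$ be independent and
  uniform in $[Y]$, where $t\leq\frac1{100}\log Y$. Then
  $\chi(\{\xi_1,\ldots,\xi_t\})\leq3$ with probability at least
  $1-Y^{-1/10}$.
\end{lemma}

\begin{proof}
  For a prime $q$ with $5\leq q\leq Y^{1/5}$, let $E_q$ be the event
  that $\norm{\xi_i/q}\geq1/3$ for all $i$. On $E_q$ the map
  $x\mapsto\lfloor3\{x/q\}\rfloor$ is a proper coloring. Let $Z$ be the
  number of events $E_q$ that occur.

  For distinct $q,q'$, the residues of $(\xi_1,\ldots,\xi_t)$ modulo
  $qq'$ are uniform up to an error $tqq'/Y\leq Y^{-1/2}$ in total
  variation. So $E_q$ and $E_{q'}$ have covariance $O(Y^{-1/2})$. At
  least a quarter of the residues modulo $q$ are allowed, so $E_q$ has
  probability at least $4^{-t}-Y^{-1/2}\geq Y^{-1/60}$. There are more
  than $Y^{1/6}$ primes in our range. Hence $\E Z\geq Y^{3/20}$ and
  $\operatorname{Var}Z\leq\E Z+O(1)$, and Chebyshev's inequality
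  finishes the proof.
\end{proof}

\begin{definition}
  A set $W\subset\N$ is (multiplicatively) \emph{$J$-syndetic in $[N]$}
  if for every positive integer $r\leq N/J$ there is $j\in[J]$ with
  $jr\in W$. It is \emph{$J$-syndetic} if this holds for all $N$.
\end{definition}

\begin{proposition}\label{P:hit}
  Let $C,J\in\N$, and let $N$ be large in terms of $C$ and $J$. Let
  $\mathcal{W}$ be a family of at most $N^C$ sets, each $J$-syndetic in
  $[N]$. Then some $R\subset[N]$ with $\chi(R)\leq\kappa$ intersects
  every member of $\mathcal{W}$.
\end{proposition}

The idea is this. We view an integer as a string of $L$ digits together
with a leading part. An element of $R$ moves one digit by an element of
a Bohr--Hamming ball, and moves the leading part by a random amount
attached to that digit. As in \cite{Kr}, a sign detects the move of a
digit unless the digit lies in a small exceptional zone. We choose the
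zone according to the statistics of the string, so that few digits lie
in it. The moves of those few digits are then detected in the leading
part. The use of a random object whose small pieces are easy to color
goes back to Erd\H{o}s \cite{E}.

\begin{proof}[Proof of Proposition~\ref{P:hit}]
  Put $h=3C+2$ and $\varepsilon=1/(200(3C+1)J^2)$. For $\alpha\in\T^n$
  let $\Phi(\alpha)=\sum_{s=1}^n\cos2\pi\alpha_s$. By the central limit
  theorem we can fix $n\geq3$ such that
  \begin{equation}\label{E:zone}
    \{\alpha\in\T^n\colon|\Phi(\alpha)|\leq h+7\}
    \text{ has measure at most }\varepsilon/2.
  \end{equation}
  Let $H$ be a multiple of $J$ that is large in terms of $C,J,n$. Put
  $B=4H$ and $\tau=\lceil(3C+1)J^2\log B\rceil$. Let $L$ be the largest
  integer with $B^{2L+1}\leq N$, and put $Y=B^L$. We may assume that
  $L$ is large in terms of all earlier parameters. In particular
  $|\mathcal{W}|\leq B^{3CL}$.

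  For each $0\leq i<L$ choose a point $\theta^{(i)}\in\T^n$ and $\tau$
  elements of $[Y]$, all uniformly and independently. Let $\Xi_i$ be the
  set of these elements, and define
  $$
  R_i=\big\{\rho B^i+\xi Y\colon
  \rho\in\mathcal{H}(\theta^{(i)})\cap[H],\ \xi\in\Xi_i\big\},
  \qquad R=\bigcup_{i<L}R_i\subset[N].
  $$

  (i) \emph{Intersecting the family.} Fix $W\in\mathcal{W}$ and $i$.
  Call $\xi\in[Y]$ rich if the set
  $W_\xi=\{\rho\in[H]\colon\rho B^i+\xi Y\in W\}$ has at least $H/J^2$
  elements. For all $\xi'\in[Y/J]$ and $\rho'\in[H/J]$ there is
  $j\in[J]$ with $j\rho'\in W_{j\xi'}$. Taking the most popular $j$, we
  see that every $\xi'\in[Y/J]$ has a rich multiple $j\xi'$ with
  $j\in[J]$. So there are at least $Y/J^2$ rich values, and $\Xi_i$
  contains none of them with probability at most
  $(1-J^{-2})^\tau\leq B^{-3C-1}$.

  If $\Xi_i$ contains a rich $\xi$, then by Lemma~\ref{L:ball} the ball
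  $\mathcal{H}(\theta^{(i)})$ misses $W_\xi$ with probability
  $O_{C,J,n}(H^{-3C-2})\leq B^{-3C-1}$. The sets $R_i$ are independent,
  so $R$ misses some member of $\mathcal{W}$ with probability at most
  $$
  B^{3CL}\big(2B^{-3C-1}\big)^L<1/2.
  $$

  (ii) \emph{Small sets of digits.} We have
  $\varepsilon L\tau\leq\frac1{100}\log Y$. By Lemma~\ref{L:random},
  outside an event of probability at most $2^LY^{-1/10}<1/2$, the graph
  of $\bigcup_{i\in I}\Xi_i$ has a proper coloring $c_I\colon\Z\to[3]$
  for every $I$ with $|I|\leq\varepsilon L$. Fix an outcome for which
  these colorings exist and $R$ intersects every member of
  $\mathcal{W}$. It remains to bound $\chi(R)$.

  (iii) \emph{A graph without carries.} Let $\mathcal{G}$ be the graph
  with vertices $(x_0,\ldots,x_{L-1};y)\in\Z^L\times\Z$, in which an
  edge in direction $i$ adds an element of $\mathcal{H}(\theta^{(i)})$
  to $x_i$ and an element of $\Xi_i$ to $y$. We color $\mathcal{G}$
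  with $3^6$ colors.

  Let $\Omega=(\frac1n\Z/\Z)^n$. The $i$-th \emph{letter}
  $a_i\in\Omega$ of a vertex is obtained by rounding each coordinate of
  $x_i\theta^{(i)}$ down to a multiple of $1/n$. For $\alpha\in\T^n$
  and $a\in\Omega$, let $\sigma_\alpha(a)=0$ if
  $|\Phi(a+\alpha)|\leq h+7$, and let $\sigma_\alpha(a)=\pm1$ be the
  sign of $\Phi(a+\alpha)$ otherwise.

  An edge in direction $i$ replaces the letter $a=a_i$ by a letter $a'$
  and keeps the other letters. All but at most $h$ coordinates of
  $a'-a$ are within $2/n$ of $1/2$. Hence
  $|\Phi(a+\alpha)+\Phi(a'+\alpha)|\leq2h+4\pi<2(h+7)$, and for every
  $\alpha$,
  \begin{equation}\label{E:sign}
    \sigma_\alpha(a)\neq\sigma_\alpha(a')\quad\text{or}\quad
    \sigma_\alpha(a)=\sigma_\alpha(a')=0.
  \end{equation}

  By \eqref{E:zone} and averaging, for each vector
  $v=(v_a)_{a\in\Omega}$ of nonnegative integers we can fix a point
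  $\alpha(v)\in\T^n$ such that
  $$
  \sum_{a\colon\sigma_{\alpha(v)}(a)=0}v_a\leq
  \frac{\varepsilon}{2}\sum_{a\in\Omega}v_a.
  $$
  Given a vertex, let $z_a$ be the number of $i$ with $a_i=a$. For
  $j\in\{0,1,2\}$ put
  $$
  v^{(j)}=\Big(\Big\lfloor\frac{z_a+j}{3}\Big\rfloor\Big)_{a\in\Omega},
  \qquad\alpha_j=\alpha(v^{(j)}),\qquad
  I_j=\{i\colon\sigma_{\alpha_j}(a_i)=0\}.
  $$
  Since $|z_a-3v^{(j)}_a|\leq2$ and $L$ is large,
  $$
  |I_j|\leq\frac{\varepsilon}{2}(L+2|\Omega|)+2|\Omega|\leq\varepsilon L.
  $$
  The color of the vertex consists of the three pairs
  $$
  \Big(\sum_{i<L}\sigma_{\alpha_j}(a_i)\bmod3,\ \ c_{I_j}(y)\Big),
  \qquad j=0,1,2.
  $$

  Consider an edge in direction $i$. It changes at most two of the
  counts $z_a$, each by $1$, and each such change affects $v^{(j)}$ for
  exactly one $j$. So for some $j$ the two endpoints have the same
  $v^{(j)}$, and hence the same $\alpha_j$. Apply \eqref{E:sign} with
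  this $\alpha_j$. In the first case the sums modulo $3$ differ. In the
  second case the endpoints have the same set $I_j$, and $i\in I_j$. As
  $y$ moves by an element of $\Xi_i$, the values of $c_{I_j}$ differ.
  So the coloring is proper.

  (iv) \emph{Carries.} Map an integer $z=\sum_{i<L}x_iB^i+yY$, where
  $0\leq x_i<B$ and $y\in\Z$, to the vertex
  $\pi(z)=(x_0,\ldots,x_{L-1};y)$. Put $o=2H\sum_{i<L}B^i$, and let
  $r\in R_i$. If $x_i<3H$, adding $r$ causes no carry, so $\pi(z)$ and
  $\pi(z+r)$ are adjacent in $\mathcal{G}$. If $x_i\geq3H$, the $i$-th
  digit of $z+o$ lies between $H$ and $2H$, so $\pi(z+o)$ and
  $\pi(z+o+r)$ are adjacent. Coloring $z$ by the colors of $\pi(z)$ and
  $\pi(z+o)$ gives $\chi(R)\leq3^{12}$.
\end{proof}

Finite examples will be combined by dilating them, as in \cite{Kr}. The
next lemma shows that infinitely many can be combined at a total cost of
a factor $2$.

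\begin{lemma}\label{L:glue}
  Let $\lambda\in\N$. To every $P\in\N$ and every finite
  $D\subset2P\N$ with $\chi(D)\leq\lambda$ one can assign
  $P^*(P,D)\in\N$ so that the following holds. Suppose that $P_1$ is
  even, that the finite sets $D_i\subset2P_i\N$ have
  $\chi(D_i)\leq\lambda$, and that $P^*(P_i,D_i)$ divides $P_{i+1}$ for
  all $i$. Then $\chi\big(\bigcup_iD_i\big)\leq2\lambda$.
\end{lemma}

\begin{proof}
  The graph of $D/P$ has a proper coloring $c\colon\Z\to\Z/\lambda\Z$.
  We may take $c$ periodic: find two disjoint intervals of length
  $\max D$ that are colored alike, and repeat the block between their
  left endpoints. We may also assume $c(0)=0$. Choose a period
  $w>\max D$ and put $P^*(P,D)=2Pw$.

  Let $c_i,w_i$ correspond to $(P_i,D_i)$. By compactness it is enough
  to color $\N$. For $x\in\N$ put
  $$
  o_i=\frac12\sum_{j<i}P_j,\qquad
  u_i(x)=\Big\lfloor\frac{x+o_i}{P_i}\Big\rfloor.
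  $$
  Since $o_i\leq P_i/2$, we have $u_i(x)=0$ for large $i$. Color $x$ by
  $$
  \Big(\sum_ic_i(u_i(x)),\ \sum_iu_i(x)\Big)
  \in\Z/\lambda\Z\times\Z/2\Z.
  $$

  Now pass from $x$ to $x+t$ with $t\in D_i$. For $j<i$, the value
  $u_j$ changes by a multiple of $2w_j$, which affects neither sum. The
  value $u_i$ changes by the even number $t/P_i$, and $c_i(u_i)$
  changes. For $j>i$ we have $t<P_j/2$. So $u_j$ increases by $1$ if
  $(x,x+t]$ contains a point congruent to $-o_j$ modulo $P_j$, and is
  unchanged otherwise. This happens for at most one $j>i$, because
  $o_{j'}-o_j\equiv P_j/2\pmod{P_j}$ whenever $j'>j$. If it happens,
  the second sum changes. If not, the first sum changes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
  Each $W\in\mathcal{W}$ is $J$-syndetic for some $J$. Otherwise its
  complement contains a set $\{r,2r,\ldots,Jr\}$ for every $J$, and so
  is a set of topological recurrence. Hence
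  $\mathcal{W}=\bigcup_i\mathcal{W}_i$, where $\mathcal{W}_i$ has
  polynomial complexity and consists of $i$-syndetic sets.

  Start with $P_1=2$. Given $P_i$, the sets $\{r\colon2P_ir\in W\}$,
  $W\in\mathcal{W}_i$, are again $i$-syndetic and form a family of
  polynomial complexity. Proposition~\ref{P:hit} gives a finite set $R$
  with $\chi(R)\leq\kappa$ that intersects all of them. Put $D_i=2P_iR$
  and $P_{i+1}=P^*(P_i,D_i)$. Dilation does not change $\chi$, so
  $D=\bigcup_iD_i$ works by Lemma~\ref{L:glue}.
\end{proof}

\section{Good sets for multiple recurrence}\label{S:good}

Fix $\ell,K\geq2$. We use $m=(\ell+1)(2+3+\cdots+K)$ variables
$d=(d_{k,a,i})$, where $2\leq k\leq K$, $1\leq a\leq k$ and
$0\leq i\leq\ell$, and the forms
$$
Q_k(d)=\sum_{i=0}^{\ell}\ \prod_{a=1}^kd_{k,a,i},\qquad 2\leq k\leq K.
$$
Let $M>\ell$ be prime and $V=\F_M^m$. Then $V$ is the direct sum of
subspaces $V_{k,a}\cong\F_M^{\ell+1}$, one for each pair $(k,a)$. For
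nonzero $r\in\F_M$ define
$$
\Sigma_r=\{d\in V\colon Q_2(d)=\cdots=Q_K(d)=r\},
$$
$$
\Lambda_r(f_0,\ldots,f_\ell)=
\E_{x\in V}\E_{d\in\Sigma_r}\prod_{j=0}^\ell f_j(x+jd),
\qquad\Lambda_r(A)=\Lambda_r({\bf 1}_A,\ldots,{\bf 1}_A).
$$

\begin{example}
  Let $A$ be the set of $x$ with $\norm{Q_2(x)/M}\leq1/100$. Since
  $$
  Q_2(x)-2Q_2(x+d)+Q_2(x+2d)=2Q_2(d),
  $$
  we have $\Lambda_r(A)=0$ unless $\norm{2r/M}\leq1/25$. This is the
  obstruction found in \cite{FLW1}. So $\Lambda_r(A)$ does depend on
  $r$. We will see that, up to a small error that is uniform in $r$, it
  can do so in only $M^{O(1)}$ ways.
\end{example}

For a subgroup $H$ of a finite abelian group $V$, the Gowers norms of
$f\colon V\to\R$ along $H$ are given by
$$
\norm{f}_{U^s(H)}^{2^s}=\E_{x\in V}\E_{h\in H^s}
\prod_{\epsilon\in\{0,1\}^s}f(x+\epsilon\cdot h).
$$
A \emph{modulus} is a positive function $\omega$ with
$\omega(\eta)\to0$ as $\eta\to0$. We call $F\colon V\to[-1,1]$
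\emph{$(s,\omega)$-anti-uniform along $H$} if
$|\E_xF(x)f(x)|\leq\omega(\eta)$ for all $\eta>0$ and all
$f\colon V\to[-1,1]$ with $\norm{f}_{U^s(H)}\leq\eta$. The following is
the concatenation theorem for anti-uniformity norms of \cite{TZ}, in the
case of subgroups.

\begin{theorem}[{\bf Tao and Ziegler}]\label{T:TZ}
  Given $s_1,s_2\in\N$ and moduli $\omega_1,\omega_2$, there is a
  modulus $\omega$ with the following property. In any finite abelian
  group, a function that is $(s_i,\omega_i)$-anti-uniform along
  subgroups $H_i$, $i=1,2$, is $(s_1+s_2-1,\omega)$-anti-uniform along
  $H_1+H_2$.
\end{theorem}

\begin{lemma}\label{L:control}
  There are $s\geq2$ and a modulus $\omega$, depending only on $\ell$
  and $K$, with the following property. If
  $f_0,\ldots,f_\ell\colon V\to[-1,1]$ and
  $\norm{f_i}_{U^s(V)}\leq\eta$ for some $i$, then
  $|\Lambda_r(f_0,\ldots,f_\ell)|\leq\omega(\eta)$ for all $r\neq0$.
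\end{lemma}

\begin{proof}
  Fix $(k,a)$. Choose $d$ uniformly in $\Sigma_r$ and condition on its
  components outside $V_{k,a}$. The remaining component is uniform on
  the hyperplane $\{y\in V_{k,a}\colon u\cdot y=r\}$, where $u$ is the
  coordinatewise product of the components in $V_{k,a'}$, $a'\neq a$.
  Thus $d$ is uniform on a coset of $u^\perp\subset V_{k,a}$. The usual
  generalized von Neumann inequality on the cosets of $u^\perp$,
  followed by H\"older's inequality, gives
  $$
  |\Lambda_r(f_0,\ldots,f_\ell)|^{2^\ell}\leq
  \E_u\norm{f_i}_{U^\ell(u^\perp)}^{2^\ell}.
  $$

  The components in $V_{k,a'}$, $a'\neq a$, are uniform subject only to
  $u\neq0$. So, up to $O(1/M)$ in total variation, $u$ is uniform among
  nonzero vectors. If $u$ is exactly uniform and $h_1,\ldots,h_\ell$
  are chosen uniformly from $u^\perp$, the law of $(h_1,\ldots,h_\ell)$
  is invariant under $GL(V_{k,a})$. These vectors are linearly
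  independent with probability $1-O(1/M)$, because
  $\dim u^\perp=\ell$. Hence their law is within $O(1/M)$ of the
  uniform law on $V_{k,a}^\ell$, and
  $$
  |\Lambda_r(f_0,\ldots,f_\ell)|^{2^\ell}\leq
  \norm{f_i}_{U^\ell(V_{k,a})}^{2^\ell}+O_{\ell,K}(1/M).
  $$

  For each fixed $M$ we also have
  $|\Lambda_r(f_0,\ldots,f_\ell)|=O_M(\norm{f_i}_{U^\ell(V_{k,a})})$,
  since $U^\ell(V_{k,a})$ is a norm on a finite dimensional space.
  Together, these two bounds show that
  $$
  F(x)=\E_{d\in\Sigma_r}\prod_{j\neq i}f_j(x+(j-i)d)
  $$
  is $(\ell,\omega_0)$-anti-uniform along every $V_{k,a}$, for a modulus
  $\omega_0$ that depends only on $\ell$ and $K$. Now apply
  Theorem~\ref{T:TZ} repeatedly.
\end{proof}

By a \emph{nilmanifold} we mean $G/\Gamma$, with $G$ a connected and
simply connected nilpotent Lie group and $\Gamma$ a lattice. We need the
inverse theorem of \cite{GTZ}:

\begin{theorem}[{\bf Green, Tao and Ziegler}]\label{T:GTZ}
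  For $s\geq2$ and $\eta>0$ there are $c>0$ and a finite list of
  $(s-1)$-step nilmanifolds, with Riemannian metrics, such that the
  following holds. If $f\colon\Z\to[-1,1]$ is supported on $[N]$ and
  $$
  \sum_{x\in\Z,\,h\in\Z^s}\ \prod_{\epsilon\in\{0,1\}^s}
  f(x+\epsilon\cdot h)\geq\eta N^{s+1},
  $$
  then $|\E_{t\in[N]}f(t)F(a^tx)|\geq c$ for some $G/\Gamma$ in the
  list, some $a\in G$ and $x\in G/\Gamma$, and some $(1/c)$-Lipschitz
  function $F$ with $|F|\leq1$.
\end{theorem}

The next lemma rests on the known fact that there are essentially only
polynomially many such sequences. Altman \cite{Alt} used this fact in
connection with random differences.

\begin{lemma}\label{L:entropy}
  Let $s\geq2$ and $\eta>0$, and let $M$ be large. If $\mathcal{A}$ is a
  family of subsets of $V$ with
  $\norm{{\bf 1}_A-{\bf 1}_{A'}}_{U^s(V)}>\eta$ for all distinct
  $A,A'\in\mathcal{A}$, then $|\mathcal{A}|\leq M^{O_{m,s,\eta}(1)}$.
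\end{lemma}

\begin{proof}
  We first check that, up to a uniform error $c/2$ on $[N]$, there are
  only $N^{O(1)}$ sequences $F(a^tx)$ in Theorem~\ref{T:GTZ}. Boundedly
  many functions $F$ suffice, by the Arzel\`a--Ascoli theorem. Let
  $G=G_0=G_1\supset G_2\supset\cdots$ be the lower central series. The
  sequences
  $$
  g(t)=g_0g_1^{\binom t1}\cdots g_{s-1}^{\binom t{s-1}},
  \qquad g_j\in G_j,
  $$
  form a group (see \cite[Section~6]{GT}), and $a^tx=g(t)\Gamma$ for one
  of them. Multiplying on the right by $\gamma^{\binom tj}$, with
  $\gamma\in\Gamma\cap G_j$, preserves $g(t)\Gamma$ and
  $g_0,\ldots,g_{j-1}$, and replaces $g_j$ by $g_j\gamma$. So we may take
  all $g_j$ in a fixed compact set. The group law is polynomial in
  exponential coordinates. Hence moving the $g_j$ by $N^{-C_1}$, with
  $C_1$ large, multiplies each $g(t)$, $t\in[N]$, on the left by an
  element close to the identity. This proves the claim.

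  Cut $V$ into $5^m$ boxes whose sides are intervals of at most $M/4$
  residues. If $f\colon V\to[-1,1]$ has $\norm{f}_{U^s(V)}>\eta$, its
  restriction to some box has norm at least $5^{-m}\eta$. Translate this
  box into $[0,M/4]^m$ and send it into $[M^m]$ by
  $x\mapsto1+\sum_jx_jM^{j-1}$. This map preserves the relations
  $x+x'=y+y'$ in both directions, so it preserves parallelepipeds, and
  Theorem~\ref{T:GTZ} applies. We obtain $c'>0$ and a family
  $\mathcal{N}$ of $M^{O(1)}$ functions on $V$, bounded by $1$, such that
  every such $f$ has $|\E_xf(x)\nu(x)|\geq c'$ for some
  $\nu\in\mathcal{N}$.

  Sample $t=\lceil C_2\log M\rceil$ independent uniform points of $V$,
  with $C_2$ large. By Hoeffding's inequality, for each
  $A\in\mathcal{A}$, with probability at least $1/2$ the sample mean of
  ${\bf 1}_A\nu$ is within $c'/3$ of the true mean for all
  $\nu\in\mathcal{N}$. So some sample has this property for at least half
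  of the sets in $\mathcal{A}$. No two of these sets agree on the
  sample, whence $|\mathcal{A}|\leq2^{t+1}$.
\end{proof}

\begin{proposition}\label{P:field}
  Let $\delta>0$, and let the prime $M$ be large. There is a set of
  integers $R\subset[1,M/4]$ with $\chi(R)\leq\kappa$ such that every
  $A\subset V$ of density at least $\delta$ has $\Lambda_r(A)>0$ for some
  $r\in R$.
\end{proposition}

\begin{proof}
  We start with an averaging argument in the style of Varnavides
  \cite{V}. Let $N_1$ be given by Theorem~\ref{T:BL} for the density
  $\delta/2$ and the map $v(j)=(j^{K!/k})_{2\leq k\leq K}$. Write
  $d\in V$ as $d_2+\cdots+d_K$ with $d_k\in\bigoplus_aV_{k,a}$, and put
  $j*d=\sum_kj^{K!/k}d_k$. For $j\in[N_1]$ and $M>N_1$, the map
  $d\mapsto j*d$ is a bijection from $\Sigma_r$ to $\Sigma_{j^{K!}r}$.

  Let $A$ have density at least $\delta$, and let $d\in V$. For a
  proportion at least $\delta/2$ of the points $x\in V$, the set of
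  $t\in[N_1]^{K-1}$ with $x+\sum_kt_kd_k\in A$ has density at least
  $\delta/2$. It then contains a progression of length $\ell+1$ with
  difference $v(j)$, where necessarily $j\leq N_1$. Summing over the
  possible first terms, we get
  $$
  \sum_{j=1}^{N_1}\E_{x\in V}\prod_{i=0}^\ell{\bf 1}_A\big(x+i(j*d)\big)
  \geq\frac{\delta}{2N_1^{K-1}}.
  $$
  Put $c=\delta/(2N_1^K)$, $J=N_1^{K!}$ and $N=\lfloor M/4\rfloor$.
  Averaging over $d\in\Sigma_r$ shows that
  $$
  W_A=\{r\in[N]\colon\Lambda_r(A)\geq c\}
  $$
  is $J$-syndetic in $[N]$.

  Take $s$ and $\omega$ from Lemma~\ref{L:control}, and choose $\eta>0$
  with $(\ell+1)\omega(\eta)\leq c/2$. Among the sets of density at least
  $\delta$, let $\mathcal{A}$ be a maximal family as in
  Lemma~\ref{L:entropy}. None of $c,J,s,\eta$ depends on $M$. So for
  large $M$, Proposition~\ref{P:hit} gives $R\subset[N]$ with
  $\chi(R)\leq\kappa$ that intersects $W_{A'}$ for every
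  $A'\in\mathcal{A}$.

  Any $A$ of density at least $\delta$ satisfies
  $\norm{{\bf 1}_A-{\bf 1}_{A'}}_{U^s(V)}\leq\eta$ for some
  $A'\in\mathcal{A}$. Take $r\in R\cap W_{A'}$. Replacing
  ${\bf 1}_{A'}$ by ${\bf 1}_A$ in one argument at a time, we get
  $\Lambda_r(A)\geq c-(\ell+1)\omega(\eta)>0$.
\end{proof}

We now return to the integers. Given a system and a set $A$, write
$$
C_A(t)=\mu(A\cap T^{-t}A\cap\cdots\cap T^{-\ell t}A).
$$

\begin{proposition}\label{P:dense}
  For every $\delta>0$ there is an even continuous function
  $\phi\colon\T\to[0,1]$ with the following properties.

  \textup{(i)} For every $\gamma\in\R$ we have
  $\chi(\{t\in\N\colon\phi(t\gamma)>0\})\leq\kappa^3$.

  \textup{(ii)} Let $u_1,\ldots,u_h\in\Q[t]$ vanish at $0$ and have
  degrees between $2$ and $K$. Let $1,\gamma_1,\ldots,\gamma_h$ be
  linearly independent over $\Q$, and put
  $w(t)=\prod_i\phi(u_i(t)\gamma_i)$. Then there is $c_0>0$ such that
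  $$
  \liminf_{N\to\infty}\E_{t\in[N]}\,w(bt)\,C_A(bt)\geq c_0
  $$
  for every $b\in\N$, every system, and every $A$ with
  $\mu(A)\geq\delta$.
\end{proposition}

\begin{proof}
  Take $M>3$ and $R$ from Proposition~\ref{P:field}, for the density
  $4^{-m}\delta/2$. Let $\phi$ be even and continuous, equal to $1$
  within distance $1/(12M)$ of the set $\pm R/M\subset\T$, and equal to
  $0$ at distance $1/(6M)$ or more from it.

  (i) For $x\in\Z$ and $j\in\{0,1,2\}$ put $y_j(x)=M\{x\gamma+j/3\}$.
  Suppose that
  $$
  (x'-x)\gamma\equiv(r+z)/M\pmod1,\qquad r\in R,\quad|z|<1/6.
  $$
  The three numbers $y_j(x)$ are equally spaced modulo $M$. They are also
  equally spaced modulo $1$, since $3\nmid M$. So at most one of them
  satisfies $y_j(x)+r+z\geq M$, and at most one satisfies
  $\norm{y_j(x)}<1/6$. For a remaining index $j$ we have
  $\lfloor y_j(x')\rfloor=\lfloor y_j(x)\rfloor+r$. So we may color $x$
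  by the colors of the three integers $\lfloor y_j(x)\rfloor$ in a proper
  coloring for $R$.

  (ii) Let $\Delta$ be the set of $d\in\Z^m\cap[-M/4,M/4]^m$ such that
  every $Q_k(d)$ lies in $\pm R$ modulo $M$. Then $\Delta=-\Delta$ and
  $0\notin\Delta$. For $g\in\N^m$ we expand in multi-indices:
  $$
  u_i(b\,d\cdot g)\gamma_i=\sum_{1\leq|\beta|\leq k_i}
  \big(c_{i,\beta}\,b^{|\beta|}g^\beta\gamma_i\big)\,d^\beta,
  \qquad k_i=\deg u_i.
  $$
  Here $c_{i,\beta}\in\Q$, and $c_{i,\beta}\neq0$ when $|\beta|=k_i$. By
  Weyl's theorem, the numbers in parentheses with $c_{i,\beta}\neq0$ are
  jointly equidistributed modulo $1$ as $g$ ranges over $[N]^m$ and
  $N\to\infty$.

  Call $g$ good if each of these numbers is within $\eta$, modulo $1$, of
  the coefficient of $d^\beta$ in $Q_{k_i}/M$. Here $\eta>0$ is small in
  terms of $M,m,K$. The good $g$ have a density $\sigma>0$ that does not
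  depend on $b$, and they satisfy
  \begin{equation}\label{E:weight}
    w(b\,d\cdot g)=1\quad\text{for all }d\in\Delta.
  \end{equation}

  Fix a good $g$ and let $\mathcal{B}=\Z^m\cap[0,M/4]^m$. For $x$ in a set
  of measure at least $\delta/2$, the set
  $\{v\in\mathcal{B}\colon T^{b\,v\cdot g}x\in A\}$ has density at least
  $\delta/2$ in $\mathcal{B}$. By Proposition~\ref{P:field} it contains,
  modulo $M$, a progression of length $\ell+1$ with difference in some
  $\Sigma_r$, $r\in R$. Since it lies in $\mathcal{B}$, this is a genuine
  progression, with difference in $\Delta$. There are at most $M^{2m}$
  progressions in $\mathcal{B}$, so one of them serves for a set of $x$ of
  measure at least $c_1=\delta/(2M^{2m})$. Reversing it if necessary, we
  find $d\in\Delta$ such that $t=d\cdot g\geq0$ and $C_A(bt)\geq c_1$. By
  \eqref{E:weight}, also $w(bt)=1$.

  If $g\in[N]^m$ then $t\leq mMN$, and each value of $t$ arises from at
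  most $|\Delta|N^{m-1}$ such $g$. So the integers $t$ with
  $w(bt)C_A(bt)\geq c_1$ have lower density at least
  $\sigma/(mM|\Delta|)$.
\end{proof}

To replace $t$ by a polynomial we use nilsequences. A \emph{basic
nilsequence} is a sequence $F(g(t)\Gamma)$, where $F$ is a continuous
function on a nilmanifold $G/\Gamma$ and $g$ is a polynomial sequence in
$G$. Products of basic nilsequences are basic nilsequences. The
decomposition below is from \cite{BHK}, and the assertion about
polynomials is from \cite{Le}.

\begin{theorem}[{\bf Bergelson, Host and Kra; Le}]\label{T:BHK}
  In an ergodic invertible system we have $C_A=\nu+z$, where $\nu$ is a
  uniform limit of basic nilsequences and $\E_{n\in[N]}|z(p(n))|\to0$ for
  every nonconstant $p\in\Z[n]$.
\end{theorem}

Equidistribution statements like the next one were used for a similar
purpose in \cite{FLW2}.

\begin{lemma}\label{L:nil}
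  For every basic nilsequence $\psi$ there is $b\in\N$ such that, for
  every nonconstant $p\in\Z[n]$ and every real polynomial
  $\theta\notin\R[p]+\Q[n]$,
  \begin{gather*}
    \lim_{N\to\infty}\E_{n\in[N]}\psi(bp(n))
    =\lim_{N\to\infty}\E_{t\in[N]}\psi(bt),\\
    \lim_{N\to\infty}\E_{n\in[N]}\psi(bp(n))\,e(\theta(n))=0.
  \end{gather*}
\end{lemma}

\begin{proof}
  We use two results of Leibman \cite{Lei}; see also
  \cite[Sections~1 and~2]{GT}. First, for some $b$ we can write
  $\psi(bt)=F(g(t)\Gamma)$ with $g(t)\Gamma$ equidistributed in
  $G/\Gamma$. Second, a polynomial orbit $g(t)\Gamma$ is equidistributed
  if and only if $\zeta\circ g\notin\R+\Q[t]$ for every nonzero continuous
  homomorphism $\zeta\colon G\to\R$ with $\zeta(\Gamma)\subset\Z$.

  If a real polynomial $f$ is not in $\R+\Q[t]$, then $f\circ p$ is not
  in $\R+\Q[n]$, as one sees from the highest irrational coefficient of
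  $f$. So $g(p(n))\Gamma$ is equidistributed, which gives the first limit.
  By the hypothesis on $\theta$, no polynomial
  $\zeta(g(p(n)))+j\theta(n)$ with $j\in\Z\setminus\{0\}$ lies in
  $\R+\Q[n]$, even for $\zeta=0$. So $(g(p(n))\Gamma,\theta(n))$ is
  equidistributed in $G/\Gamma\times\T$, which gives the second.
\end{proof}

\begin{proposition}\label{P:piece}
  Let $\delta>0$, $\ell\geq2$ and $P\in\N$. Let $p$ and the members of a
  finite set $\mathcal{Q}$ be nonconstant integer polynomials that vanish
  at $0$, and suppose that no $q\in\mathcal{Q}$ is a rational multiple of
  $p$. Then there is a finite set $S\subset P\N$ such that $p(S)$ is
  $(\delta,\ell)$-recurrent and $\chi(q(S))\leq\kappa^3$ for every
  $q\in\mathcal{Q}$.
\end{proposition}

\begin{proof}
  We may assume that $p$ has positive leading coefficient. Let
  $\mathcal{Q}'=\mathcal{Q}\cap\Q[p]$ and
  $\mathcal{Q}''=\mathcal{Q}\setminus\mathcal{Q}'$. Each
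  $q\in\mathcal{Q}'$ equals $u_q\circ p$, where $u_q\in\Q[t]$,
  $u_q(0)=0$ and $\deg u_q\geq2$. Let $K\geq2$ bound these degrees, and
  take $\phi$ from Proposition~\ref{P:dense}. Let
  $\phi_0\colon\T\to[0,1]$ be a nonzero continuous function supported in
  $(1/3,2/3)$. Choose numbers $\gamma_q$, $q\in\mathcal{Q}$, that together
  with $1$ are linearly independent over $\Q$, and put
  $$
  w(t)=\prod_{q\in\mathcal{Q}'}\phi(u_q(t)\gamma_q),\qquad
  w_0(n)=\prod_{q\in\mathcal{Q}''}\phi_0(q(n)\gamma_q),
  $$
  $$
  S_\infty=\{n\in P\N\colon w(p(n))\,w_0(n)>0\}.
  $$
  Then $\chi(q(S_\infty))$ is at most $\kappa^3$ for $q\in\mathcal{Q}'$,
  and at most $3$ for $q\in\mathcal{Q}''$.

  Suppose that $p(S)$ is not $(\delta,\ell)$-recurrent for any finite
  $S\subset S_\infty$. Represent the counterexamples by shift invariant
  measures on $\{0,1\}^\Z$, with $A=\{x\colon x_0=1\}$. Take a weak limit,
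  and then an ergodic component that gives $A$ measure at least $\delta$.
  We obtain an ergodic invertible system with $\mu(A)\geq\delta$ and
  $C_A(t)=0$ for all $t\in p(S_\infty)$. Thus
  \begin{equation}\label{E:zero}
    C_A(p(n))\,w(p(n))\,w_0(n)=0\quad\text{for all large }n\in P\N.
  \end{equation}

  Let $c_0$ be as in Proposition~\ref{P:dense}, put
  $\lambda=(\int\phi_0)^{|\mathcal{Q}''|}$, and choose $\varepsilon>0$ with
  $\lambda(c_0-\varepsilon)>\varepsilon$. Write $C_A=\nu+z$ as in
  Theorem~\ref{T:BHK}. Taking real parts, we find a real basic
  nilsequence $\nu'$ with $|C_A-\nu'|\leq\varepsilon+|z|$. Apply
  Lemma~\ref{L:nil} to $\psi=w\nu'$ to get $b$. Since $c_0$ does not
  depend on $b$,
  $$
  \lim_{N\to\infty}\E_{t\in[N]}\psi(bt)\geq c_0-\varepsilon.
  $$

  The polynomial $\tilde p(n)=p(bPn)/b$ has integer coefficients. We claim
  that
  $$
  \theta(n)=\sum_{q\in\mathcal{Q}''}j_q\gamma_q\,q(bPn)
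  \notin\R[\tilde p]+\Q[n]
  $$
  whenever the integers $j_q$ are not all zero. Suppose not, and take $q$
  with $j_q\neq0$. Apply to all coefficients a $\Q$-linear map $\R\to\Q$
  that sends $\gamma_q$ to $1$, and sends $1$ and the other $\gamma_{q'}$
  to $0$. This gives $q(bPn)\in\Q[\tilde p]$, that is, $q\in\Q[p]$,
  contrary to $q\in\mathcal{Q}''$.

  Approximating $\phi_0$ by trigonometric polynomials, we now get from
  Lemma~\ref{L:nil} that
  $$
  \lim_{N\to\infty}\E_{n\in[N]}\psi(p(bPn))\,w_0(bPn)
  =\lambda\lim_{N\to\infty}\E_{t\in[N]}\psi(bt)>\varepsilon.
  $$
  By \eqref{E:zero} and Theorem~\ref{T:BHK}, the left side is at most
  $\varepsilon$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}]
  Let $p_1,p_2,\ldots$ list $\mathcal{P}$ with every member repeated
  infinitely often. Let $q_1,q_2,\ldots$ list the polynomials in (ii) that
  vanish at $0$, if there are any. Put $P_1=2$. Given $P_i$,
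  Proposition~\ref{P:piece} provides a finite set $S_i\subset2P_i\N$ such
  that $p_i(S_i)$ is $(1/i,i+1)$-recurrent and
  $\chi(q_j(S_i))\leq\kappa^3$ for $j\leq i$. Note that
  $q_j(S_i)\subset2P_i\N$. Let $P_{i+1}$ be a common multiple of $(i+1)!$
  and of the numbers $P^*(P_i,q_j(S_i))$, $j\leq i$, from
  Lemma~\ref{L:glue} with $\lambda=\kappa^3$.

  The set $S=\bigcup_iS_i$ satisfies (i). By Lemma~\ref{L:glue},
  $$
  \chi\Big(\bigcup_{i\geq j}q_j(S_i)\Big)\leq2\kappa^3.
  $$
  Finite sets have finite chromatic number, and
  $\chi(D\cup D')\leq\chi(D)\chi(D')$. So $\chi(q_j(S))<\infty$.

  Finally, let $q(0)\neq0$ and put $a=|q(0)|+1$. All but finitely many
  $n\in S$ are divisible by $a$, and for these $a\nmid q(n)$. Coloring by
  residues modulo $a$, we again get $\chi(q(S))<\infty$.
\end{proof}

\begin{remarks}
  No attempt was made to reduce the number of colors. The proof treats
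  powers of one transformation, and one member of $\mathcal{P}$ at a time.
  It does not show that $p(S)$ is good for commuting transformations, as
  the sets in \cite{FLW1} are, because Lemma~\ref{L:control} has no direct
  analogue there.
\end{remarks}

\section{Combinatorial consequences}\label{S:comb}

By Furstenberg's correspondence principle \cite{Fu}, a set of multiple
recurrence supplies common differences for arbitrarily long progressions
in every set of positive upper density. On the other hand, if $D$ is not
a set of topological recurrence, then some set $\Lambda\subset\Z$ with
bounded gaps has $(\Lambda-\Lambda)\cap D=\varnothing$: take the times at
which a point of a minimal system visits a suitable open set. So
Theorem~\ref{T:A} gives:

\begin{corollary}\label{C:powers}
  For every nonempty $G\subset\N$ there is $S\subset\N$ with the following
  properties. If $k\in G$, every set of positive upper density contains
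  arbitrarily long arithmetic progressions with common difference in
  $S^k$. If $k\notin G$, there is a set with bounded gaps in which no two
  elements differ by a member of $S^k$.
\end{corollary}

A \emph{nil-Bohr neighborhood of $0$} is a set
$\{n\in\N\colon\norm{f_j(n)}<\varepsilon\text{ for all }j\}$, defined by
finitely many expressions
$f_j(n)=\alpha_1n^{k_1}\langle\alpha_2n^{k_2}\langle\cdots\rangle\rangle$.
Here $\alpha_i\in\R$, $k_i\in\N$, and $\langle\cdot\rangle$ is the nearest
integer. Every set of multiple recurrence intersects every such
neighborhood \cite{HSY}; see also \cite[Section~1]{AF}. Substituting $n^2$
for $n$ preserves the form of the $f_j$, so the squares of a set of
multiple recurrence do so as well. Taking $G=\{1\}$ and $k=2$ in
Corollary~\ref{C:powers}, we obtain the following, which strengthens the
theorem of \cite{Alw} from three-term progressions to pairs.

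\begin{corollary}
  There is a set $\Lambda\subset\Z$ with bounded gaps such that every
  nil-Bohr neighborhood of $0$ contains a perfect square that is not in
  $\Lambda-\Lambda$.
\end{corollary}

\end{document}
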